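\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\<{\langle}\def\>{\rangle}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cS{\mathcal S}
\def\cR{\mathcal R}\def\cE{\mathcal E}
\def\ep{\varepsilon}\def\ga{\gamma}

\title{Well-posedness of the martingale problem for super-Brownian motion
with locally interactive motion and branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study super-Brownian motion on the line in which the diffusion rate, the
drift and the branching rate of a particle all depend on the population density
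at its position. The density solves a quasilinear SPDE with square-root
space-time white noise. Under local Lipschitz and ellipticity conditions, bounded
solutions of the martingale problem are shown to be unique in law. Existence,
H\"older continuity and convergence of the underlying particle systems are also
obtained. In particular, the Burgers superprocess of Bonnet and Adler is well
posed. The proof rests on bounds for the second differences of the semigroup of
a particle system.
\end{abstract}

\section{Introduction and main results}

Denote by $M(\R)$ the space of finite Borel measures on $\R$ with the weak
topology, and by $\<\nu,\phi\>$ the integral of $\phi$ against a measure or a
density $\nu$. Given functions $D,b,\ga$ on $\R_+$, we study continuous
$M(\R)$-valued processes $X_t(dx)=\mu_t(x)dx$ which solve the following
martingale problem (MP): for every $\phi\in C_b^2(\R)$,
\begin{equation}\label{mp1}
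M_t(\phi)=\<X_t,\phi\>-\<X_0,\phi\>
-\int_0^t\big\<X_s,\tfrac12D(\mu_s)\phi''+b(\mu_s)\phi'\big\>ds
\end{equation}
is a continuous local martingale, and
\begin{equation}\label{mp2}
\<M(\phi)\>_t=\int_0^t\<X_s,\ga(\mu_s)\phi^2\>ds .
\end{equation}
Thus a particle at a point where the density is $u$ diffuses at rate $D(u)$, has
drift $b(u)$ and branches critically at rate $\ga(u)$. Put
\[
\Phi(u)=uD(u),\qquad f(u)=ub(u),\qquad a(u)=u\ga(u).
\]
Then the MP is the weak form of the stochastic partial differential equation
\begin{equation}\label{spde}
\partial_t\mu=\tfrac12\Delta\Phi(\mu)-\nabla f(\mu)+\sqrt{a(\mu)}\,\dot W ,
\end{equation}
where $\dot W$ is space-time white noise. A solution is called \emph{bounded} if,
almost surely, $\mu$ is jointly continuous and is bounded on $[0,T]\times\R$ for
each $T$. Initial densities are taken from the set $\cS$ of bounded, nonnegative,
uniformly H\"older continuous functions $\mu_0$ (of any exponent) with
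$\<\mu_0,\cosh\><\infty$.

For constant coefficients $X$ is a super-Brownian motion, and its law is
determined by the log-Laplace equation of Watanabe \cite{W68}. Motions which
depend on the population through Lipschitz functionals of the measure $X_t$ were
treated by Perkins \cite[Chapter V]{P02} and by Donnelly and Kurtz \cite{DK99}.
The value of the density at a point is not such a functional. The pathwise
uniqueness theorem of Mytnik and Perkins \cite{MP11} does not cover a square-root
noise coefficient either.

There has been recent progress when only the branching is interactive. Ji, Xiong
and Yang \cite{JXY23} considered rates which are constant in space on each of
finitely many intervals, and singled out the local rate $\ga(\mu_t(x))$ as an open
problem. Li, Xiong and Yang \cite{LXY26} solved that problem for bounded,
continuous, positive rates, using a comparison of Laplace functionals and
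rescaling. For the heat equation on the circle with nondegenerate H\"older noise
coefficient, uniqueness in law was proved by Han \cite{H26}. In all these works
the motion is a Brownian motion that does not interact.

Much less is known when the motion depends on the local density, as it does in
models with crowding; see \cite{MR93,EKLRT24}. Bonnet and Adler \cite{BA07}
introduced the Burgers superprocess, for which $D$ and $\ga$ are constant and $b$
is linear. They proved existence and H\"older continuity, and left uniqueness open.
Dareiotis, Gerencs\'er and Gess \cite{DGG21} constructed solutions of porous
medium equations with multiplicative space-time white noise. To our knowledge no
uniqueness theorem was available for \eqref{spde} with branching noise and
nonlinear $\Phi$ or $f$. Girsanov's theorem cannot remove these nonlinearities,
since they give drifts which are not functions. The comparison method meets a
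different obstacle: $\Phi''$ and $f''$ produce terms of no definite sign in the
equation for the second derivative of a backward function.

We allow all three coefficients to be interactive. The first condition below is
our standing assumption, and the second is needed only for global existence.

\begin{con}\label{c1}
The functions $\Phi'$, $b$ and $\ga$ are locally Lipschitz on $\R_+$, and
$\Phi'>0$ and $\ga>0$ on $\R_+$.
\end{con}

\begin{con}\label{c2}
For some $c\in(0,1]$ we have $c\le\Phi'\le1/c$ and $|b|+\ga\le1/c$.
\end{con}

The MP is approximated by the following \emph{particle system} $(\xi_t)$ on
$\Z_n=n^{-1}\Z$, defined under Condition \ref{c2} for $n\ge2c^{-2}$. There are
$n\xi_t(x)$ particles at $x$, and finitely many in all. Each particle at $x$ jumps
one step to the left at rate $n^2D/2$ and one step to the right at rate
$n^2D/2+nb$. It dies at rate $n^2\ga/2$ and splits into two at the same rate. All
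coefficients are evaluated at $\xi_t(x)$. To approximate $\mu_0$ we take
$\xi_0(x)=n^{-1}\lfloor n^2\int_{I_x}\mu_0\rfloor$, where
$I_x=[x-\frac1{2n},x+\frac1{2n})$, and we interpolate $\xi_t$ linearly in $x$.

\begin{thm}\label{t1}
Assume Conditions \ref{c1} and \ref{c2}, and let $\mu_0\in\cS$. The particle
systems are tight as processes with values in $C_0(\R)\cap L^1(\R)$, and each limit
point is a bounded solution of the MP.
\end{thm}

\begin{thm}\label{t2}
Assume Condition \ref{c1}, and let $\mu$ be a bounded solution of the MP with
$\mu_0\in\cS$. Almost surely, for each $T$, the density is uniformly H\"older
continuous on $[0,T]\times\R$, and $\mu_t\in\cS$ for all $t$.
\end{thm}

\begin{thm}\label{main}
Assume Condition \ref{c1}. Any two bounded solutions of the MP with the same
initial density $\mu_0\in\cS$ have the same law. If Condition \ref{c2} also
holds, the particle systems converge in law to the solution.
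\end{thm}

\begin{cor}\label{burgers}
Assume Condition \ref{c1}. Suppose that $D$ is constant, $\ga$ is bounded and
$b(u)/(1+u)$ is bounded. Then for each $\mu_0\in\cS$ the MP has a bounded
solution, which is unique in law. In particular this holds for the Burgers
superprocess.
\end{cor}

\begin{rem}\rm
(i) Uniqueness persists if a growth term $\<X_s,\beta(\mu_s)\phi\>$ is added to
the integrand in \eqref{mp1}, with $\beta$ measurable and locally bounded.
Indeed, our proof identifies the law up to the first time $\sigma_R$ at which
$\|\mu_t\|_\infty+\<\mu_t,1\>$ exceeds $R$. Up to time $\sigma_R\wedge T$ the
space-time integral of $\mu\beta(\mu)^2/\ga(\mu)$ is bounded, so the growth term
is removed by Dawson's Girsanov theorem \cite{D78}.

(ii) We do not treat the porous medium case $\Phi'(0)=0$. Since we take $\ga$
locally Lipschitz, Theorem \ref{main} does not contain the full result of
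\cite{LXY26} for $D=1$ and $b=0$.
\end{rem}

Here is the plan of the uniqueness proof. Let $U_t(\xi)$ be a Laplace functional
of the particle system started from $\xi$. We show that the second differences of
$U_t$, both in the number of particles at a site and in the position of one
particle, grow at most like a small power of $n$. To this end we add a cloud of
particles and let it evolve for a short time without interacting, at a cost which
is measured by the same second differences. Where the density is not small, the
cloud is then absorbed by a change of measure. Where it is small, the cloud forms
finitely many Poisson clusters. Either mechanism gives a smooth function of the
mass of the cloud, and comparing consecutive time scales gives an inequality that
closes. A Poissonization of $U_t$ then serves as a common test function for all
solutions of the MP.

Several ingredients have predecessors. Backward functions of lattice systems are
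used in \cite{LXY26}. Removing a perturbation by a change of measure is the idea
of generalized couplings \cite{KS20,H26}. Poisson sampling of superprocesses is
studied in \cite{KR11}. Deducing regularity from the rate of approximation by
smooth functions is classical; see \cite{BC17} for probabilistic uses. Our
H\"older estimate works with spatial differences, as do Otto and Weber
\cite{OW19}, and combines a duality argument with a barrier of Krylov--Safonov type.

We fix some notation. On $\Z_n$ we write $\<g,\phi\>=n^{-1}\sum_xg(x)\phi(x)$,
$\nabla\phi(x)=n[\phi(x+\frac1n)-\phi(x)]$ and
$\Delta\phi(x)=n^2[\phi(x+\frac1n)+\phi(x-\frac1n)-2\phi(x)]$. On $\R$ these
symbols have their usual meaning. On both spaces $\delta_hg=g(\cdot+h)-g$,
\[
[g]_\alpha=\sup_{0<h\le1}h^{-\alpha}\|\delta_hg\|_\infty,\qquad
\|g\|_\alpha=\<|g|,1\>+[g]_\alpha,\qquad
g^h(x)=h^{-1}\big\<g(x+\cdot),(1-|\cdot|/h)^+\big\>.
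\]
Note that
\begin{equation}\label{sup}
\|g\|_\infty\le h^{-1}\<|g|,1\>+h^\alpha[g]_\alpha,\qquad 0<h\le1 .
\end{equation}
We put $\bar t=t+n^{-2}$ and $\theta=c^2/24$. The horizon $T$ is fixed, $n$ is
large, and $K$ denotes constants which do not depend on $n$.

Theorems \ref{t1} and \ref{t2} are proved in Section 2, and Theorem \ref{main} and
its corollary in Section 3. Three deterministic lemmas are collected in Section 4.

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

In the lemmas of this section Condition \ref{c2} is in force. The particle system
satisfies
\begin{equation}\label{pmp}
\<\xi_t,\phi\>=\<\xi_0,\phi\>
+\int_0^t\big[\tfrac12\<\Phi(\xi_s),\Delta\phi\>+\<f(\xi_s),\nabla\phi\>\big]ds
+M_t(\phi)
\end{equation}
with martingales $M(\phi)$. For a deterministic kernel $k_s(z)$, the martingale
$Y=\int\<k_s,dM_s\>$ has jumps at most $J=2\|k\|_\infty/n^2$, and its predictable
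bracket satisfies
\begin{equation}\label{br}
\<Y\>_t\le K\int_0^t\Big\<\xi_s,\max_{|h|\le1/n}k_s(\cdot+h)^2\Big\>ds .
\end{equation}
For $p\ge2$, Burkholder's inequality \cite[Theorem 21.1]{B73} gives
\begin{equation}\label{bdg}
\E\sup_{s\le t}|Y_s|^p\le K\,\E\big[\<Y\>_t^{p/2}+J^{p-2}\<Y\>_t\big].
\end{equation}
In particular, the total mass is a martingale with
\begin{equation}\label{mass}
\E\sup_{t\le T}\<\xi_t,1\>^p\le K(1+\<\xi_0,1\>)^p.
\end{equation}

Let $q_t$ be the heat kernel of $\Delta/2$ on $\Z_n$, normalized by $\<q_t,1\>=1$,
so that
\[
q_t(x)=\frac1{2\pi}\int_{-\pi n}^{\pi n}e^{i\lambda x-tn^2(1-\cos(\lambda/n))}d\lambda .
\]
Shifting the contour by $\pm i/\sqrt{\bar t}$ gives
\begin{equation}\label{ker}
|\nabla^jq_t(x)|\le K\bar t^{-(1+j)/2}e^{-|x|/\sqrt{\bar t}},\qquad j=0,1,2 .
\end{equation}
Define
\[
Z_t(x)=\int_0^t\<q_{t-s}(x-\cdot),dM_s\>,\qquad
\xi^*=\sup_{t\le T}\big(\|\xi_t\|_\infty+\<\xi_t,1\>\big),
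\]
and, with suprema over times in $[0,T]$ and all sites,
\[
\Xi=\sup|Z_t(x)|+\sup\frac{|Z_t(x)-Z_s(z)|}{(|t-s|+|x-z|+n^{-2})^{1/8}} .
\]

\begin{lemma}\label{lZ}
For $p\ge32$ we have $\E\,\Xi^p\le K\,\E(1+\xi^*)^{p/2}$. The same bound holds on
$\R$, with $n=\infty$, for the stochastic convolution $Z$ of the martingale measure
of a solution of the MP stopped at a time $\sigma\le T$. In that case $\xi^*$ is
replaced by the corresponding supremum for $\mu$ over $[0,\sigma]$, the constant
depends only on $p,T,\sup\ga$, and $Z_t(x)\to0$ as $|x|\to\infty$, uniformly in
$t\le T$, whenever the right side is finite.
\end{lemma}

\begin{proof}
Let $t\le t'$ belong to the grid $n^{-4}\Z$, let $h\in\Z_n$, and suppose that
$d=|h|+\sqrt{t'-t}$ is positive, so that $d\ge n^{-2}$. The increment
$Z_{t'}(x+h)-Z_t(x)$ is the integral against $M$ of a kernel $k_s(x-\cdot)$ with
$|k|\le n$. Plancherel's identity gives $\int\<k_s^2,1\>ds\le Kd$. By \eqref{br},
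the bracket $Q(x)$ of this integral satisfies both $Q(x)\le Kd\xi^*$ and
$\<Q,1\>\le Kd\xi^*$. Hence \eqref{bdg} yields
\begin{equation}\label{zinc}
\E\big\<|Z_{t'}(\cdot+h)-Z_t|^p,1\big\>\le Kd^{p/2}\,\E(1+\xi^*)^{p/2}.
\end{equation}
The bilinear interpolation of $Z$ from the space-time grid satisfies the same
bound for all increments. Since $Z_0=0$, the $p$th moment of its norm in the
Sobolev space $W^{1/5,p}([0,T]\times\R)$ is at most $K\E(1+\xi^*)^{p/2}$. This
space embeds in $C^{1/8}$.

Between grid times we use $dZ=\frac12\Delta Z\,dt+dM$. The drift contributes at
most $Kn^{-2}\sup|Z|$. By \eqref{bdg}, the $p$th moments of the oscillations of
$M$, summed over all sites and all grid intervals, are at most
$Kn^{4-p}\E(1+\xi^*)^{p/2}$. This proves the first assertion. On $\R$, the bound
\eqref{zinc} holds for all increments by the Burkholder--Davis--Gundy inequality
for martingale measures \cite{W86}. Finally, a uniformly continuous function in
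$L^p$ vanishes at infinity.
\end{proof}

\begin{lemma}\label{lH}
Let $0<\alpha<\theta$ and
\[
\Theta=\sup_{t\le T}\|\xi_t\|_\alpha
+\sup_{s,t\le T}\frac{\|\xi_t-\xi_s\|_\infty}{(|t-s|+n^{-2})^{\alpha/4}} .
\]
Then $\E\Theta^p\le K(1+\|\xi_0\|_\alpha)^p$ for each $p\ge1$ and every initial
configuration.
\end{lemma}

\begin{proof}
By \eqref{pmp}, $v=\xi-Z$ satisfies the equation of Lemma \ref{lA} with
$g=f(\xi)$. Write $V=\sup_{t\le T}[v_t]_\alpha$, which is finite on the lattice,
and $S=\sup_{t\le T}\|\xi_t\|_\infty$. Lemma \ref{lA} with $\rho=\lambda h\le1$ gives
\[
h^{-\alpha}\|\delta_hv_t^h\|_\infty
\le K\lambda^{\alpha-\theta}V+K\lambda^3\big([\xi_0]_\alpha+\Xi+S\big).
\]
We apply Lemma \ref{lB} and fix $\lambda$ so large that the term in $V$ can be
absorbed. This gives $V\le K([\xi_0]_\alpha+\Xi+S)$. By \eqref{sup} with a small
fixed $h$, the term $S$ can be absorbed as well, and so
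\[
\sup_{t\le T}\|\xi_t\|_\alpha
\le K\Big([\xi_0]_\alpha+\Xi+\sup_{t\le T}\<\xi_t,1\>\Big).
\]
For fixed $n$ the left side has finite moments, by \eqref{mass}. The exponent
$p/2$ in Lemma \ref{lZ} now gives the required bound for it, and hence for $\Xi$.

Testing the equation for $v$ against the kernel which defines $v^h$, we get
\begin{equation}\label{time}
\|v_t-v_s\|_\infty\le2h^\alpha V+K|t-s|h^{-2}(S+\Xi),\qquad h\le1 .
\end{equation}
Take $h$ of order $(|t-s|+n^{-2})^{1/4}$ to complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For small $\alpha$, both $\|\xi_0\|_\alpha$ and $\<\xi_0,\cosh\>$ are bounded in
$n$. By \eqref{pmp}, $e^{-Kt}\<\xi_t,\cosh\>$ is a nonnegative supermartingale for
a suitable $K$. Together with Lemma \ref{lH} and the Arzel\`a--Ascoli theorem,
this gives tightness, with continuous and bounded limits. For $\phi\in C_c^3(\R)$
the drift in \eqref{pmp} converges to that in \eqref{mp1}, and
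\[
\<M(\phi)\>_t=\int_0^t\<a(\xi_s),\phi^2\>ds+O(n^{-2})\int_0^t\<\xi_s,1\>ds .
\]
The moment bounds provide uniform integrability, so every limit point satisfies
\eqref{mp1} and \eqref{mp2} for such $\phi$. The extension to $C_b^2(\R)$ follows
by dominated convergence.
\end{proof}

\begin{lemma}\label{lS}
Let $\mu_0\in\cS$ be H\"older continuous of order $\alpha_0\le1/8$, and put
$\alpha=\theta\alpha_0/4$. Suppose that a jointly continuous $\mu$ solves the MP up
to a stopping time $\sigma\le T$, and that $\|\mu_t\|_\infty+\<\mu_t,1\>\le R$ on
$[0,\sigma]$. Then almost surely
\[
\sup_{t\le\sigma}\big(\|\mu_t\|_\alpha+\<\mu_t,\cosh\>\big)<\infty,
\]
and $t\mapsto\mu_t$ is $\alpha/4$-H\"older continuous on $[0,\sigma]$ in the
supremum norm.
\end{lemma}

\begin{proof}
By Lemma \ref{lZ}, $\Xi<\infty$. Apply Lemma \ref{lA} on $\R$ to $v=\mu-Z$ with
$\rho=h^{1-\alpha_0/4}$, bounding $\omega_\rho(v_s)$ by $2\|v_s\|_\infty$. It shows
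that $h^{-\alpha}\|\delta_hv_t^h\|_\infty$ is bounded in $t\le\sigma$ and $h\le1$.
Lemma \ref{lB} and \eqref{time} give the H\"older bounds. Next let
$\phi_\ep=1/(\ep+1/\cosh)$. Since $|\phi_\ep'|+|\phi_\ep''|\le K\phi_\ep$, the
process $e^{-Kt}\<\mu_t,\phi_\ep\>$ stopped at $\sigma$ is a supermartingale for a
$K$ independent of $\ep$. Use the maximal inequality and let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Define the truncated coefficients
\begin{equation}\label{trunc}
\Phi_R(u)=\Phi(u\wedge R)+\Phi'(R)(u-R)^+,\qquad
b_R(u)=b(u\wedge R),\qquad\ga_R(u)=\ga(u\wedge R).
\end{equation}
They satisfy Condition \ref{c2}, and $\mu$ solves the corresponding MP up to
\begin{equation}\label{sig}
\sigma_R=\inf\{t:\|\mu_t\|_\infty+\<\mu_t,1\>>R\}.
\end{equation}
For a bounded solution $\sigma_R\to\infty$ almost surely, so Lemma \ref{lS} gives
the result.
\end{proof}

\section{Proof of Theorem \ref{main}}

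Up to and including Proposition \ref{pC} we assume Condition \ref{c2} and that
\begin{equation}\label{reg}
\ga\ge c,\qquad \Phi',\,D,\,b,\,\ga,\,f,\,a\ \text{ are Lipschitz on }\R_+ .
\end{equation}
The coefficients \eqref{trunc} have these properties. Fix $\alpha\in(0,\theta)$ and
a nonnegative $\phi\in C_c^2(\R)$, and let
\[
F(\xi)=e^{-\<\xi,\phi\>},\qquad U_t(\xi)=\E[F(\xi_t)\mid\xi_0=\xi].
\]
Let $e_x=n^{-1}1_{\{x\}}$ be the configuration with one particle at $x$, and put
$\cD_xU(\xi)=n^2[U(\xi+e_x)-U(\xi)]$. In $\nabla\cD_xU$ and $\Delta\cD_xU$ the
operators $\nabla,\Delta$ act on the variable $x$. The backward equation of the
particle system is
\begin{equation}\label{gen}
\partial_tU_t(\xi)=\frac1n\sum_z\Big\{\tfrac12\Phi(\xi(z))\Delta\cD_z
+f(\xi(z))\nabla\cD_z+\tfrac12a(\xi(z))\cD_z^2\Big\}U_t(\xi-e_z),
\end{equation}
where empty sites contribute nothing.

We use the parameters
\[
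\eta=\alpha^2/1000,\qquad y=n^{-5\eta},\qquad
\tau=n^{-40\eta/\alpha}=n^{-\alpha/25},\qquad m_*=3\lceil2/\eta\rceil .
\]
Note that $\tau\le n^{-320\eta}$. For $0\le m\le m_*$ let
\[
\cG_m=\{\xi:\|\xi\|_\alpha\le n^{\eta(1+m/m_*)}\}.
\]
Let $A_m,B_m,C_m,H_m$ be the suprema of
\[
|\cD_xU_t(\xi)|,\qquad|\cD_x^2U_t(\xi)|,\qquad
|\Delta\cD_xU_t(\xi)|,\qquad|\nabla\cD_xU_t(\xi)|,
\]
respectively, over $t\le T$, $x\in\Z_n$ and $\xi\in\cG_m$. Put $N_m=B_m+C_m+H_m$.
Since $0\le U\le1$, these four differences are at most $Kn^4$ at every
configuration. Our first goal is Proposition \ref{pN}, which improves this bound
on $\cG_0$ to $Kn^{\alpha/5}$.

A quantity is \emph{negligible} if it is $O(n^{-j})$ for every $j$, uniformly in
all the parameters involved. An event holds \emph{with overwhelming probability}
(w.o.p.) if its complement has negligible probability. In Lemmas
\ref{lG}--\ref{lLap} we fix $m<m_*$, $t\le T$, $x\in\Z_n$ and $\xi\in\cG_m$, and the
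particle system starts from $\xi$.

\begin{lemma}\label{lG}
The following statements hold w.o.p. Every configuration $\xi'$ with
$\|\xi'-\xi_r\|_\alpha\le2n^\eta$ for some $r\le T$ belongs to $\cG_{m+1}$, and
\[
|\xi_r(z)-\xi(x)|\le y/2\qquad\text{for }r\le\tau,\ |z-x|\le\tau^{1/4}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lH}, w.o.p. $\Theta\le n^{\eta/(2m_*)}(1+\|\xi\|_\alpha)\le n^{3\eta}$.
Both statements follow, because $\tau^{\alpha/4}=n^{-10\eta}$.
\end{proof}

A \emph{free cloud} with parameters $\kappa\in[c,1/c]$ and $\ga_0\in[0,1/c]$ is the
particle system $(\pi_r)$ with the constant coefficients $D=\kappa$, $b=0$,
$\ga=\ga_0$, taken independent of $(\xi_r)$. We say that it has \emph{mass $\ep$} if
it starts from a Poisson number of particles at $x$ with mean $\ep n^2$. Then
$\E\pi_r(z)=\ep q_{\kappa r}(z-x)$.

\begin{lemma}\label{lP}
Let $r\le2\tau^2$ and $\ep\le\bar r^{3/4}$. W.o.p., a free cloud $\pi_r$ of mass
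$\ep$ is supported in $\{|z-x|\le\tau^{1/4}\}$ and satisfies $\|\pi_r\|_\infty\le y$
and $\|\pi_r\|_\alpha\le n^\eta$.
\end{lemma}

\begin{proof}
By \eqref{ker}, the expected number of particles outside the stated interval is
negligible. Fix $p\ge2$ and let $G(s)=\sup_z(\E\pi_s(z)^p)^{1/p}$. The initial mass
has $L^p$ norm at most $K\bar\ep$, where $\bar\ep=\ep+n^{-2}$. The mild form of
\eqref{pmp} for $\pi$, together with \eqref{br}, \eqref{bdg} and \eqref{ker}, gives
\[
G(s)\le K\big(\bar\ep\,\bar s^{-1/2}+I(s)^{1/2}+n^{-1}\big),\qquad
I(s)=\int_0^s(s-s')^{-1/2}G(s')ds' .
\]
Thus $I^*=\sup_{s\le r}I(s)$ satisfies
$I^*\le K\bar\ep+K\sqrt r\,(\sqrt{I^*}+n^{-1})$, whence $I^*\le K(\bar\ep+\bar r)$.
It follows that $G(r)\le K\bar r^{1/4}$, and that
$G(s)\le K(\bar\ep\,\bar s^{-1/2}+1)$ for $s\le r$.

By \eqref{ker}, $\<(\delta_hq_{\kappa s})^2,1\>\le Kh^{1/2}\bar s^{-3/4}$. Using the
mild form again, we bound the $L^p$ norm of $\delta_h\pi_r(z)$ by
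\[
K\bar\ep\,h^{1/4}\bar r^{-5/8}
+Kh^{1/4}\Big(\int_0^r(r-s+n^{-2})^{-3/4}G(s)ds\Big)^{1/2}+Kn^{-1}\le Kh^{1/4}.
\]
Since $p$ is arbitrary, a union bound over $O(n^2)$ pairs of sites completes the
proof.
\end{proof}

Let $w=\xi_r+\pi_r$. On functions of $w$, the generator of the pair $(\xi_r,\pi_r)$
has the form \eqref{gen}, with the coefficients $\Phi(\xi_r)+\kappa\pi_r$,
$f(\xi_r)$ and $a(\xi_r)+\ga_0\pi_r$ in place of $\Phi(w)$, $f(w)$ and $a(w)$.
Therefore, for $r\le t$,
\begin{equation}\label{drift}
\frac d{dr}\E\,U_{t-r}(\xi_r+\pi_r)=-\E\,\cR_r,
\end{equation}
where, with all brackets evaluated at $z$,
\begin{align*}
\cR_r=\frac1n\sum_z\Big\{&\tfrac12[\Phi(w)-\Phi(\xi_r)-\kappa\pi_r]\Delta\cD_z
+[f(w)-f(\xi_r)]\nabla\cD_z\\
&+\tfrac12[a(w)-a(\xi_r)-\ga_0\pi_r]\cD_z^2\Big\}U_{t-r}(w-e_z).
\end{align*}
Each bracket is at most $K\pi_r(z)$ in absolute value. On the events of Lemmas
\ref{lG} and \ref{lP} we have $w-e_z\in\cG_{m+1}$, and so
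\begin{equation}\label{Rb}
|\cR_r|\le KN_{m+1}\<\pi_r,1\>.
\end{equation}
Off these events we still have $|\cR_r|\le Kn^4\<\pi_r,1\>$, so their complement
contributes a negligible amount to $\E|\cR_r|$.

Call a function $\psi(\ep)$ \emph{smooth at scale $\ell$} if, for each $p\ge1$, we
have $|\psi^{(p)}|\le K_p\ell^{-p}$ on $[0,\ell]$, with $K_p$ independent of all the
parameters. For a free cloud of mass $\ep$, the function
\[
\psi_0(\ep)=\E\,U_t(\xi+\pi_0)
\]
is smooth at scale $n^{-2}$, and $\psi_0^{(j)}(0)=\cD_x^jU_t(\xi)$. In the next two
lemmas we connect $\psi_0$ with functions which are smooth at much larger scales.

\begin{lemma}\label{lBig}
If $\xi(x)\ge y$, then
\[
|\cD_xU_t(\xi)|\le K\tau^2N_{m+1}+K\tau^{-2},\qquad
|\cD_x^2U_t(\xi)|\le KyN_{m+1}+K\tau^{-4}.
\]
\end{lemma}

\begin{proof}
Let $s$ range over the numbers $2^in^{-8/3}\le\tau^2$, $i\ge0$, and put
$\ell_s=ys^{3/4}$. Take a free cloud of mass $\ep$ with $\kappa=1$ and $\ga_0=0$.
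Remove each of its particles at an independent time which is uniform on $[s,2s]$.
At every time the remaining particles form a Poisson configuration, and Lemma
\ref{lP} applies to it. We compensate for the removals by giving $(\xi_r)$
additional births at $z$ at the rate $\ep\nu_r(z)$, where
\[
\nu_r(z)=ns^{-1}q_r(z-x)\,1_{\{s\le r\le2s\}}\,1_{\{\xi_{r-}(z)\ge y/2\}} .
\]
Write $\E^\ep$ for the resulting expectation, and define
\[
\psi_s(\ep)=\E^\ep\,U_{t-s'}(\xi_{s'}+\pi_{s'}),\qquad s'=t\wedge2s .
\]

\emph{Step 1: $\psi_s$ is smooth at scale $\ell_s$.} The original birth rate at $z$
is $n^3a(\xi_{r-}(z))/2$. Let $\vartheta_r(z)$ be the ratio of $\nu_r(z)$ to this
rate. By \eqref{reg} and \eqref{ker}, $\vartheta\le Kn^{-2}s^{-3/2}/y$. By Girsanov's
theorem for point processes \cite[Chapter VI]{Br81}, the new law has density
\[
\cE_\ep=\prod_{\text{births }(r,z)}\big(1+\ep\vartheta_r(z)\big)\,
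\exp\Big(-\ep\int\sum_z\nu_r(z)dr\Big)
\]
with respect to the original one. This is the stochastic exponential of $\ep Y$,
where $Y$ is the integral of $\vartheta$ against the compensated births. Its bracket
is
\[
\<Y\>=\int\sum_z\vartheta_r(z)\nu_r(z)dr\le n^2\sup\vartheta\le Ks^{-3/2}/y .
\]
For complex $\ep$, the process $|\cE_\ep|^2e^{-|\ep|^2\<Y\>}$ is a nonnegative local
martingale. Hence
\begin{equation}\label{E2}
\E|\cE_\ep|^2\le\exp\big(K|\ep|^2s^{-3/2}/y\big),
\end{equation}
which is bounded for $|\ep|\le2\ell_s$. If $t\ge2s$, then
$\psi_s(\ep)=\E[\cE_\ep U_{t-2s}(\xi_{2s})]$. If $t<2s$, then
$\psi_s(\ep)=e^{-\ep\lambda}\E[\cE_\ep F(\xi_t)]$ for some
$\lambda\in[0,\|\phi\|_\infty]$. In both cases $\psi_s$ is entire and bounded by $K$
for $|\ep|\le2\ell_s$, and Cauchy's estimates apply.

\emph{Step 2: consecutive scales.} Let $0\le\ep\le\ell_s$. By \eqref{E2} and the
Cauchy--Schwarz inequality, the event of Lemma \ref{lG} holds w.o.p. under the new
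law as well. For $r\in[s,2s]$, the removals and the additional births add two terms
to \eqref{drift}. By Mecke's formula for the Poisson configuration $\pi_r$, their
sum is
\[
-\frac\ep{ns}\sum_zq_r(z-x)\,
\E^\ep\big[1_{\{\xi_r(z)<y/2\}}\cD_zU_{t-r}(\xi_r+\pi_r)\big].
\]
This is negligible by Lemma \ref{lG} and \eqref{ker}, since $\xi(x)\ge y$. The
constructions for $s$ and for $s/2$ agree up to time $s/2$. We integrate
\eqref{drift} from that time on for each of them, using \eqref{Rb}. Up to a
negligible term, this gives
\[
|\psi_s(\ep)-\psi_{s/2}(\ep)|\le K\ep sN_{m+1},\qquad\ep\le\ell_{s/2}.
\]
For the smallest $s$ we have $\ell_s\le n^{-2}$, so Lemma \ref{lP} applies from time
$0$ on. The same bound then holds for $\psi_s-\psi_0$ and $\ep\le\ell_s$.

By Lemma \ref{lC}, the first and second derivatives at $0$ of each of these
differences are bounded by
\[
KsN_{m+1}+n^{-1}\qquad\text{and}\qquad Kn^\eta y^{-1}s^{1/4}N_{m+1}+n^{-1},
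\]
respectively. We sum over $s$, and note that $n^\eta y^{-1}\tau^{1/2}\le y$. For the
largest $s$, Step 1 gives $|\psi_s^{(j)}(0)|\le K(y\tau^{3/2})^{-j}\le K\tau^{-2j}$
for $j=1,2$. The lemma follows.
\end{proof}

\begin{lemma}\label{lSmall}
If $\xi(x)<y$, then
\[
|\cD_xU_t(\xi)|\le K\tau^2N_{m+1}+K\tau^{-2},\qquad
|\cD_x^2U_t(\xi)|\le Kn^{2\eta}(yN_{m+1}+H_{m+1})+K\tau^{-4}.
\]
\end{lemma}

\begin{proof}
Take a free cloud of mass $\ep$ with $\kappa=\Phi'(0)$ and $\ga_0=\ga(0)$. Let
$s_i=(2^i-1)n^{-2}$, so that $s_{i+1}-s_i=\bar s_i=2^in^{-2}$, and let $i$ range over
the indices with $\bar s_i\le\tau^2$. Define
\[
\psi_i(\ep)=\E\,U_{t-s}(\xi_s+\pi_s),\qquad s=s_i\wedge t .
\]
For $i=0$ this agrees with the earlier definition.

A single particle has descendants at time $s$ with probability
$(1+\ga_0n^2s/2)^{-1}$. Thus $\pi_s$ is a compound Poisson sum of nonempty clusters,
with an intensity $\ep\,\Pi_s$ such that the total mass $|\Pi_s|$ is at most
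$K/\bar s$. For a bounded function $G$, the $p$th derivative of $\E G(\pi_s)$ in
$\ep$ is the integral against $\Pi_s^{\otimes p}$ of an expected $p$-fold
difference of $G$. It is therefore at most $(2|\Pi_s|)^p\|G\|_\infty$. So $\psi_i$
is smooth at scale $\bar s_i$ if $s_i\le t$. This is also true if $s_i>t$, because
then $\psi_i(\ep)=e^{-\ep\lambda}U_t(\xi)$ with $0\le\lambda\le\|\phi\|_\infty$.

Let $\ep\le\bar s_i$ and $r\in[s_i,s_{i+1}]$. On the events of Lemmas \ref{lG} and
\ref{lP} we have $w\le3y$ on the support of $\pi_r$. By \eqref{reg} and our choice
of $\kappa$ and $\ga_0$, the first and third brackets in $\cR_r$ are then at most
$Ky\pi_r(z)$. Thus \eqref{Rb} improves to
$|\cR_r|\le K(yN_{m+1}+H_{m+1})\<\pi_r,1\>$. Up to a negligible term,
\[
|\psi_{i+1}(\ep)-\psi_i(\ep)|\le K\ep\,\bar s_i\,(yN_{m+1}+H_{m+1}).
\]
By Lemma \ref{lC}, the first and second derivatives of $\psi_{i+1}-\psi_i$ at $0$
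are bounded by $K\bar s_iN_{m+1}+n^{-1}$ and $Kn^\eta(yN_{m+1}+H_{m+1})+n^{-1}$.
There are $O(\log n)$ indices, and for the last one
$|\psi_i^{(j)}(0)|\le K\tau^{-2j}$. Summing over $i$ gives the result.
\end{proof}

\begin{lemma}\label{lLap}
We have
\[
|\Delta\cD_xU_t(\xi)|\le K+K\tau^{-1}A_{m+1}+K(\log n)(yN_{m+1}+H_{m+1}+B_{m+1}).
\]
\end{lemma}

\begin{proof}
Put $\kappa=\Phi'(\xi(x))$, $\ga_0=0$ and $s=\tau\wedge t$. Apply \eqref{drift} to a
free cloud which consists of one particle started at an arbitrary site $x'$.
Subtracting the identity $U_t(\xi)=\E\,U_{t-s}(\xi_s)$ and multiplying by $n^2$, we
obtain
\begin{equation}\label{duh}
\cD_{x'}U_t(\xi)=\E\big\<q_{\kappa s}(x'-\cdot),\cD_\cdot U_{t-s}(\xi_s)\big\>
+\int_0^s\E\big\<q_{\kappa r}(x'-\cdot),S_r\big\>dr .
\end{equation}
Here, with $g^+(z)=n[g(\xi_r(z)+\frac1n)-g(\xi_r(z))]$ for $g=\Phi,f,a$,
\[
S_r(z)=\Big\{\tfrac12[\Phi^+(z)-\kappa]\Delta\cD_z+f^+(z)\nabla\cD_z
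+\tfrac12a^+(z)\cD_z^2\Big\}U_{t-r}(\xi_r).
\]
The field $S_r$ does not depend on $x'$. We keep $\kappa$ fixed, apply $\Delta$ to
\eqref{duh} in the variable $x'$, and set $x'=x$.

By \eqref{ker}, $\<|\Delta q_{\kappa r}|,1\>\le K/\bar r$. If $s=\tau$, the first
term is therefore at most $K\tau^{-1}A_{m+1}$ plus a negligible error. If $s=t$, we
let $\Delta$ act on $\cD_zF(\xi_t)=n^2(e^{-\phi(z)/n^2}-1)F(\xi_t)$ instead, and get
the bound $K$.

On the event of Lemma \ref{lG} we have $|\Phi^+(z)-\kappa|\le Ky$ for
$|z-x|\le\tau^{1/4}$. At these sites $|S_r(z)|\le K(yN_{m+1}+H_{m+1}+B_{m+1})$. The
other sites and the exceptional event contribute a negligible amount, because
$|S_r|\le Kn^4$ always. Finally, $\int_0^\tau dr/\bar r\le K\log n$.
\end{proof}

\begin{prop}\label{pN}
We have $N_0\le Kn^{\alpha/5}$.
\end{prop}

\begin{proof}
Let $m\le m_*-3$, and recall that all our suprema increase with $m$. Lemmas
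\ref{lBig} and \ref{lSmall} give
\[
A_m\le K\tau^2N_{m+1}+K\tau^{-2}.
\]
Every function $g$ on $\Z_n$ satisfies
$\|\nabla g\|_\infty\le h\|\Delta g\|_\infty+2h^{-1}\|g\|_\infty$ for positive
$h\in\Z_n$. Taking $g(x)=\cD_xU_t(\xi)$ and $h$ of order $\sqrt\tau$, we get
\[
H_m\le K\sqrt\tau\,N_{m+1}+K\tau^{-3}.
\]
These two bounds also hold with $m+1$ or $m+2$ in place of $m$. Inserting them in
Lemmas \ref{lBig} and \ref{lSmall}, and then in Lemma \ref{lLap}, we obtain in turn
\[
B_m\le Kn^{2\eta}yN_{m+2}+K\tau^{-4},\qquad
C_m\le Kn^{3\eta}yN_{m+3}+K\tau^{-5}.
\]
Since $y=n^{-5\eta}$, it follows that $N_m\le Kn^{-2\eta}N_{m+3}+K\tau^{-5}$. We
iterate this $\lceil2/\eta\rceil$ times, a number which does not depend on $n$, and
use $N_{m_*}\le Kn^4$. The result is $N_0\le K\tau^{-5}=Kn^{\alpha/5}$.
\end{proof}

We can now compare an arbitrary solution with the particle system.

\begin{prop}\label{pC}
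Under Condition \ref{c2} and \eqref{reg}, the value of $\E F(\mu_T)$ is the same for
all bounded solutions with a given initial density $\mu_0\in\cS$.
\end{prop}

\begin{proof}
Let $\alpha$ be as in Lemma \ref{lS}; it does not depend on the solution. Let
$\sigma$ be the first time at which $\|\mu_t\|_\alpha+\<\mu_t,\cosh\>$ exceeds $R$.
By Lemma \ref{lS}, $\P(\sigma\le T)\to0$ as $R\to\infty$. Constants may now depend on
$R$. Before time $\sigma$, \eqref{sup} applied locally gives
$\mu_t(x)\le Ke^{-\alpha|x|/2}$.

\emph{Step 1: a lattice version of $\mu$.} For $x\in\Z_n$ let
$\varphi_x(z)=n(1-n|z-x|)^+$. As $\mu$ is continuous, the MP extends to this test
function and reads
\[
d\<\mu_t,\varphi_x\>=\Big(\tfrac12\Delta[\Phi(\mu_t)](x)
-\nabla\hat f_t(x-\tfrac1n)\Big)dt+dM_t(\varphi_x),
\qquad\hat f_t(x)=n\int_x^{x+1/n}f(\mu_t).
\]
Here $\Delta$ and $\nabla$ are the lattice operators. To make the noises at
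different sites orthogonal, we add the solution of
\[
d\zeta_t(x)=\tfrac12\Delta\zeta_t(x)dt+dM_t(n1_{I_x}-\varphi_x),\qquad\zeta_0=0,
\]
with $M$ stopped at $\sigma$. The variable $\zeta_t(x)$ is the integral against $M$
of the difference between the piecewise constant and the piecewise linear
interpolations of $q_{t-s}(x-\cdot)$. By \eqref{ker}, for some $c_1\in(0,\alpha/2)$
depending only on $\alpha$ and $T$, the bracket of this integral is at most
\[
Kn^{-2}e^{-2c_1|x|}\int_0^T\bar s^{-3/2}ds\le Kn^{-1}e^{-2c_1|x|}.
\]
Put $L=n^\eta$. The equation for $\zeta$ shows that its time increments have $L^p$
norms at most $Kn^2|t-s|^{1/2}$. A union bound over a polynomially fine time grid
and Kolmogorov's criterion therefore show that, w.o.p.,
\begin{equation}\label{zeta}
|\zeta_t(x)|<n^{-1/4}e^{-c_1|x|}\qquad\text{for }t\le T,\ |x|\le L+1 .
\end{equation}
Let $\sigma'$ be the minimum of $T$, $\sigma$ and the first time at which
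\eqref{zeta} fails. Up to $\sigma'$, the field
\[
\tilde\mu_t(x)=\big(\<\mu_t,\varphi_x\>+\zeta_t(x)+n^{-1/4}e^{-c_1|x|}\big)
1_{\{|x|\le L\}}
\]
is nonnegative, and it differs from $\mu_t(x)$ by at most $Kn^{-\alpha}$ for
$|x|\le L$. The martingale parts of its coordinates are $M(n1_{I_x})$. They are
orthogonal, and their brackets grow at the rates $n\hat a_t(x)$, where
$\hat a_t(x)=n\int_{I_x}a(\mu_t)$.

\emph{Step 2: Poissonization.} For a nonnegative field $\tilde\mu$ on
$\{|x|\le L\}$, let $\xi$ have independent Poisson numbers of particles with means
$n\tilde\mu(x)$. Write $\mathbf E$ for the expectation over $\xi$, and put
$\Psi_t(\tilde\mu)=\mathbf E\,U_t(\xi)$. This is a smooth function of finitely many
variables, and
\[
\frac{\partial^j\Psi_t}{\partial\tilde\mu(x)^j}=n^{-j}\,\mathbf E\,\cD_x^jU_t(\xi).
\]
By \eqref{gen} and Mecke's formula, with $u_x=\xi(x)+1/n$,
\[
\partial_t\Psi_t=\frac1n\sum_x\tilde\mu(x)\,\mathbf E\Big\{\tfrac12D(u_x)\Delta\cD_x
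+b(u_x)\nabla\cD_x+\tfrac12\ga(u_x)\cD_x^2\Big\}U_t(\xi).
\]
We apply It\^o's formula and sum by parts. Before $\sigma'$, the drift of
$\Psi_{T-t}(\tilde\mu_t)$ is
\begin{align*}
\frac1n\sum_{|x|\le L}\mathbf E\Big\{
&\tfrac12\big[\Phi(\mu_t(x))+\zeta_t(x)-\tilde\mu_t(x)D(u_x)\big]\Delta\cD_x
+\big[\hat f_t(x)-\tilde\mu_t(x)b(u_x)\big]\nabla\cD_x\\
&+\tfrac12\big[\hat a_t(x)-\tilde\mu_t(x)\ga(u_x)\big]\cD_x^2\Big\}U_{T-t}(\xi),
\end{align*}
plus boundary terms of order $n^3e^{-c_1L}$. Every moment of
$\sqrt n\,|u_x-\tilde\mu_t(x)|$ under $\mathbf E$ is bounded. By \eqref{reg}, the
three brackets are therefore $O(n^{-\alpha})$ in mean square, and moreover
$\xi\in\cG_0$ w.o.p. By Proposition \ref{pN}, the drift is at most
$KLn^{-\alpha}n^{\alpha/5}$, which tends to zero.

On $\{\sigma'=T\}$, the variable $\Psi_0(\tilde\mu_T)$ differs from $F(\mu_T)$ by a
uniformly small amount. Since $0\le\Psi\le1$, we conclude that
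\[
\limsup_{n\to\infty}\big|\E F(\mu_T)-\Psi_T(\tilde\mu_0)\big|\le2\P(\sigma\le T).
\]
The number $\Psi_T(\tilde\mu_0)$ depends neither on $R$ nor on the solution. Letting
$R\to\infty$ gives $\E F(\mu_T)=\lim_n\Psi_T(\tilde\mu_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First consider the truncated coefficients \eqref{trunc}. Since $T$ and $\phi$ are
arbitrary, Proposition \ref{pC} determines the one-dimensional distributions of a
bounded solution, for every initial density in $\cS$. Conditioned on its past up to
time $s$, a bounded solution is again a bounded solution, started from $\mu_s$, and
$\mu_s\in\cS$ by Theorem \ref{t2}. Induction on the number of times now determines
the finite-dimensional distributions. Together with Theorem \ref{t1}, this shows
that the truncated problem has exactly one bounded solution law $P^R_{\mu_0}$ for
each $\mu_0\in\cS$. It is the limit of the laws of the particle systems, so it is
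measurable in $\mu_0$.

Now let $\mu$ be a bounded solution for the original coefficients, and define
$\sigma_R$ by \eqref{sig}. By Lemma \ref{lS}, $\mu_{\sigma_R}\in\cS$ on
$\{\sigma_R<\infty\}$. Continue the path after $\sigma_R$ according to
$P^R_{\mu_{\sigma_R}}$, as in \cite[Section 6.1]{SV79}. The resulting process is a
bounded solution of the truncated problem, so its law is $P^R_{\mu_0}$. Hence the
law of $\mu$ stopped at $\sigma_R$ is determined. As $\sigma_R\to\infty$ almost
surely, so is the law of $\mu$. The last assertion follows from Theorem \ref{t1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{burgers}]
After a linear time change we may assume $D=1$. Let $\mu$ have law $P^R_{\mu_0}$.
These laws are consistent up to the times $\sigma_R$. By Theorem \ref{main}, it is
enough to show that $P^R_{\mu_0}(\sigma_R\le T)\to0$ as $R\to\infty$. The total mass
is a nonnegative martingale, so it exceeds a level $m$ with probability at most
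$\<\mu_0,1\>/m$. We stop at $\sigma_R\wedge T$ or when the mass reaches $m$, and we
bound the stopped density uniformly in $R$.

Let $v=\mu-Z$ and $B=1+\|\mu_0\|_\infty+\sup|Z|$. There is a $K_1$, independent of
$R$, such that $|f(\mu)|\le K_1(v^2+B^2)$. Since $f(\mu)$ is H\"older continuous,
$w_t(x,z)=\int_z^xv_t$ is a classical solution, for $t>0$, of
\[
\partial_tw=\tfrac12(\partial_x^2+\partial_z^2)w-f(\mu_t(x))+f(\mu_t(z)).
\]
We use Kruzhkov's doubling of variables. Put $\Lambda=4K_1+1$ and
\[
\omega(h)=\Lambda^{-1}\log\big(1+\Lambda Be^{\Lambda(m+1)}h\big),
\]
and define $\ell$ by $\omega(\ell)=m+1$. Then $\ell\le1/B$, and on $[0,\ell]$ we have
$\omega'\ge B$ and $\omega''=-\Lambda(\omega')^2$.

Consider $w_t(x,z)-\omega(x-z)$ on the strip $0\le x-z\le\ell$. It is nonpositive at
$t=0$ and on both edges of the strip, and its upper limit at spatial infinity is
nonpositive. At a positive maximum we would have $v(x)=v(z)=\omega'$, and hence
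\[
0\le\partial_tw\le\omega''+2K_1\big((\omega')^2+B^2\big)
\le(4K_1-\Lambda)(\omega')^2<0 .
\]
This is impossible. So $w\le\omega$, and $v\le\omega'(0)=Be^{\Lambda(m+1)}$.

Consequently the supremum $\mu^*$ of the stopped density satisfies
$\mu^*\le K(1+\Xi)$. By Lemma \ref{lZ}, $\E(\mu^*)^p\le K+K\E(\mu^*)^{p/2}$ for
$p=32$, with $K$ independent of $R$. Thus $\E(\mu^*)^p$ is bounded in $R$. Let
$R\to\infty$ and then $m\to\infty$.
\end{proof}

\section{Appendix}

In the first two lemmas the space is either $\R$ or $\Z_n$, with constants that do
not depend on $n$. On the lattice, $h$ is a multiple of $1/n$. We put
\[
\omega_\rho(v)=\sup_{x,z}\frac{|v(x)-v(z)|}{1+|x-z|/\rho},
\]
so that $\omega_\rho(v)\le K\rho^\alpha[v]_\alpha$ for $\rho\le1$.

\begin{lemma}\label{lA}
Let $c\le\Phi'\le1/c$. Suppose that $v,Z,g$ are bounded, $v$ is continuous,
$v+Z\ge0$, and
\[
\frac d{dt}\<v_t,\phi\>=\tfrac12\<\Phi(v_t+Z_t)-Z_t,\Delta\phi\>+\<g_t,\nabla\phi\>
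\]
for smooth compactly supported $\phi$. Then for $0<h\le\rho\le1$,
\[
\|\delta_hv_t^h\|_\infty\le K\Big(\frac h\rho\Big)^\theta\sup_{s\le t}\omega_\rho(v_s)
+K\Big(\frac\rho h\Big)^3
\big(\|\delta_hv_0\|_\infty+\|\delta_hZ\|_\infty+h\|g\|_\infty\big),
\]
where the norms of $\delta_hZ$ and $g$ are taken over space and time, and $K$
depends only on $c$.
\end{lemma}

\begin{proof}
By translation it suffices to bound $\delta_hv_t^h(0)$. Write
$\delta_h\Phi(v+Z)=\kappa\,\delta_h(v+Z)$, with a measurable function $\kappa$ taking
values in $[c,1/c]$. Let $r_0=t\wedge\rho^2$, and for $0\le r\le r_0$ solve
\[
\partial_r\phi_r=\tfrac12\kappa_{t-r}\Delta\phi_r,\qquad\phi_0(x)=(1-|x|/h)^+ .
\]
Testing the equation for $\delta_hv$ against $\phi$ gives
\begin{equation}\label{dual}
h\,\delta_hv_t^h(0)=\<\delta_hv_{t-r_0},\phi_{r_0}\>
+\int_0^{r_0}\Big[\tfrac12\big\<(\kappa_{t-r}-1)\delta_hZ_{t-r},\Delta\phi_r\big\>
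+\<\delta_hg_{t-r},\nabla\phi_r\>\Big]dr .
\end{equation}
On $\R$ we first smooth $\kappa$ and $\phi_0$. All the estimates below are uniform
in the smoothing, and the additional error in \eqref{dual} tends to zero by
\eqref{en}.

\emph{Step 1: energy.} Let $w(x)=\cosh(x/\rho)$. Integration by parts and Young's
inequality give
\[
\frac d{dr}\<|\nabla\phi_r|^2,w\>
\le-\tfrac c2\<|\Delta\phi_r|^2,w\>+K\rho^{-2}\<|\nabla\phi_r|^2,w\>.
\]
Hence
\begin{equation}\label{en}
\sup_{r\le r_0}\<|\nabla\phi_r|^2,w\>+\int_0^{r_0}\<|\Delta\phi_r|^2,w\>dr\le K/h .
\end{equation}
As $\<1/w,1\>\le K\rho$, the Cauchy--Schwarz inequality bounds the integral in
\eqref{dual} by
\[
Kh(\rho/h)^{3/2}\|\delta_hZ\|_\infty+Kh^2(\rho/h)^{5/2}\|g\|_\infty .
\]

\emph{Step 2: a barrier.} Let
\[
V(s,x)=s^{-\theta}e^{-\sqrt{1+z^2}},\qquad z=x\sqrt{c/(2s)} .
\]
For any $\kappa\in[c,1/c]$, direct differentiation gives
\[
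\frac sV\Big(\partial_sV-\frac\kappa2\partial_x^2V\Big)
\ge-\theta+\frac{z^2}{4\sqrt{1+z^2}}+\frac{c^2}{4(1+z^2)^{3/2}}\ge\theta,
\]
because $\theta=c^2/24$. On the lattice, $|\Delta V-\partial_x^2V|\le KV/(ns)^2$ when
$n^2s\ge1$. So, on either space, $V(r+K_0h^2,x)$ is a supersolution of the equation
for $\phi$ if $K_0$ is a large constant. By the maximum principle,
\begin{equation}\label{bar}
0\le\phi_r(x)\le K\Big(\frac{h^2}{r+h^2}\Big)^\theta
\exp\Big(-\frac{|x|}{K\sqrt{r+h^2}}\Big).
\end{equation}
If $r_0=t$, the first term on the right of \eqref{dual} is therefore at most
$K\rho\|\delta_hv_0\|_\infty$, and the lemma follows.

\emph{Step 3: the case $r_0=\rho^2$.} Let $Y(r)=\<|\nabla\phi_r|^2,1\>$. Then
\[
Y'\le-c\<|\Delta\phi_r|^2,1\>\le-cY^2/\<\phi_r^2,1\>.
\]
For $r\in[\rho^2/2,\rho^2]$, \eqref{bar} gives $\<\phi_r^2,1\>\le K\rho(h/\rho)^{4\theta}$.
Integrating the inequality for $1/Y$ over this interval, we get
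$Y(r_0)\le K\rho^{-1}(h/\rho)^{4\theta}$. Next, with $v=v_{t-r_0}$,
\[
|\<\delta_hv,\phi_{r_0}\>|=|\<v-v(0),\delta_{-h}\phi_{r_0}\>|
\le\omega_\rho(v)\,\big\<1+|\cdot|/\rho,\ |\delta_{-h}\phi_{r_0}|\big\>.
\]
We split the last integral at $|x|=\Lambda\rho$, where $\Lambda\ge1$. Using the
Cauchy--Schwarz inequality inside and \eqref{bar} outside, we bound it by
\[
K\Lambda^{3/2}\rho^{1/2}h\,Y(r_0)^{1/2}+K\rho\,e^{-\Lambda/K}.
\]
With $\Lambda$ a large multiple of $\log(2\rho/h)$, this is at most
$Kh(h/\rho)^\theta$. The proof is complete.
\end{proof}

\begin{lemma}\label{lB}
Let $v$ be bounded and continuous, and let $\alpha\in(0,1)$. If
$\|\delta_hv^h\|_\infty\le Nh^\alpha$ for $0<h\le h_0\le1$, then
$[v]_\alpha\le K(N+h_0^{-\alpha}\|v\|_\infty)$, where $K$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
Let $h$ run through the numbers $2^{-j}$ on $\R$, or $2^j/n$ on $\Z_n$. We have
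\[
v^{2h}=\tfrac14\big(v^h(\cdot-h)+2v^h+v^h(\cdot+h)\big),
\]
so $\|v^{2h}-v^h\|_\infty\le Nh^\alpha/2$ for $h\le h_0$. On $\R$ we have $v^h\to v$
as $h\to0$, and on $\Z_n$ we have $v^{1/n}=v$. Summing gives
$\|v-v^h\|_\infty\le KNh^\alpha$, and thus $\|\delta_hv\|_\infty\le KNh^\alpha$ for
these $h\le h_0$. Binary expansion extends the bound to all $h\le h_0$. For
$h>h_0$ use $\|\delta_hv\|_\infty\le2\|v\|_\infty$.
\end{proof}

The last lemma uses the terminology of Section 3.

\begin{lemma}\label{lC}
Let $\psi$ be smooth at a scale $\ell\in[n^{-3},1]$. Suppose that, up to a
negligible term, $|\psi(\ep)|\le\ep Q$ for $0\le\ep\le\ell$. Then for large $n$,
\[
|\psi'(0)|\le KQ+n^{-1},\qquad|\psi''(0)|\le Kn^\eta Q/\ell+n^{-1}.
\]
\end{lemma}

\begin{proof}
Put $\ep=n^{-\eta}\ell$ and fix $p\ge3$. On $[0,\ep]$, the Taylor polynomial of
$\psi$ at $0$ of degree $p-1$ differs from $\psi$ by at most $K_pn^{-\eta p}$. All
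norms on the polynomials of degree $p-1$ on $[0,1]$ are equivalent. After
rescaling, this gives
\[
\ep^j|\psi^{(j)}(0)|\le K_p\Big(\sup_{[0,\ep]}|\psi|+n^{-\eta p}\Big),\qquad j=1,2 .
\]
Since $\ep\ge n^{-4}$, it suffices to choose $p\ge10/\eta$.
\end{proof}

\end{document}
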